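\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cN}{\mathcal{N}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cX}{\mathcal{X}}\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fc}{\mathfrak{c}}\newcommand{\fs}{\mathfrak{s}}\newcommand{\ft}{\mathfrak{t}}
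\newcommand{\ol}{\overline}\newcommand{\wh}{\widehat}\newcommand{\lra}{\longrightarrow}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\pdeg}{pardeg}

\begin{document}
\title{Unit-root $F$-isocrystals on hyperbolic curves over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the tame fundamental group of every hyperbolic curve over a finite field of characteristic $p\geq 7$ has semisimple $p$-adic Lie quotients of arbitrarily large dimension. So every such curve carries parabolic unit-root $F$-isocrystals with large monodromy, and every global function field of genus $\geq 2$ and characteristic $p\geq 7$ has everywhere unramified extensions whose groups are semisimple $p$-adic Lie groups. The representations come from the unitary quantum representations of surface groups. We also prove that a tame mod $p$ representation of generic inertial type lifts to a unit-root $F$-isocrystal, and so is automorphic, without any new ramification.
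\end{abstract}

\tableofcontents

\section*{Introduction}

Let $X$ be a smooth curve over $\C$ with compactification $\ol X$ and boundary $Z$. By the theorems of Narasimhan-Seshadri \cite{ns} and Mehta-Seshadri \cite{ms}, irreducible unitary representations of $\pi_1(X^{\rm an})$ correspond to stable parabolic bundles of degree $0$ on $(\ol X,Z)$. When $X$ is hyperbolic, the presentation of $\pi_1(X^{\rm an})$ shows that both sides contain many objects with large monodromy.

Suppose now that $X$ is defined over a perfect field of characteristic $p$. Extending a theorem of Crew \cite{crew}, Shiho \cite{shiho} obtained the equivalence
\begin{equation}\label{shiho}
\left(\begin{aligned}&\text{$p$-adic representations}\\&\text{of $\pi_1^t(X)$}\end{aligned}\right)
\overset{=}{\lra}
\left(\begin{aligned}&\text{semisimply adjusted parabolic unit-root}\\&\text{log convergent $F$-isocrystals on $(\ol X,Z)$}\end{aligned}\right),
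\end{equation}
which Weng \cite{weng} had asked for as a step toward a non-abelian reciprocity law. For that purpose the base field should be finite. But then it is not clear that \eqref{shiho} contains any object with infinite semisimple monodromy.

Over a number field, Fontaine-Mazur \cite[Conjecture 5a]{fm} predict that there is no such representation. Over a function field, Koshikawa \cite{koshikawa} proved that an irreducible object with finite determinant has finite monodromy if its Frobenius eigenvalues are units at \emph{all} places above $p$. The examples with infinite semisimple monodromy which we know of live on special varieties: they come from Shimura varieties, as in Drinfeld's example \cite[2.2]{koshikawa}, or from hypergeometric equations. For $\ell\neq p$, a Kodaira-Parshin family gives large $\ell$-adic monodromy on any proper hyperbolic curve. This does not work for $\ell=p$, because the $F$-isocrystal of such a family is not unit-root, and its unit-root part does not in general extend across the points where the Newton polygon jumps.

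Our main result is that the objects in question exist on all hyperbolic curves.

\begin{theorem}\label{main}
Let $X$ be a hyperbolic curve over a finite field of characteristic $p\geq 7$. Then $\pi_1^t(X)$ has semisimple $p$-adic Lie quotients of arbitrarily large dimension.
\end{theorem}

For proper $X$ these quotients are everywhere unramified. So the literal analogue of the unramified Fontaine-Mazur conjecture fails at $p$, for semisimple groups, over every global function field of genus $\geq2$ and characteristic $p\geq 7$.

\begin{corollary}\label{maincor}
Let $X$ be as above. Then both sides of \eqref{shiho} contain irreducible objects with semisimple monodromy of arbitrarily large dimension. If $X$ is proper, its function field has everywhere unramified cuspidal automorphic representations of general linear groups, with coefficients in $\Qb$, whose Satake parameters are all units and whose Langlands parameters have monodromy of arbitrarily large dimension.
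\end{corollary}

The representations are explicit and do not depend on the curve. Let $r\geq 5$ be odd or let $r=8$. In Section 2 we recall a unitary representation $R_{g,r}$ of the surface group of genus $g$, which is the adjoint of a Witten-Reshetikhin-Turaev representation. We regard it as a $p$-adic representation through an isomorphism $\C\cong\Qb$.

\begin{theorem}\label{quantum}
Assume $g\geq 2$ and $p\equiv\pm1 \bmod r$. Then, for every proper curve $X$ of genus $g$ over a finite field of characteristic $p$, the representation $R_{g,r}$ factors through the geometric fundamental group of $X$, and its isomorphism class is fixed by a power of Frobenius. Its image is not virtually abelian.
\end{theorem}

The proof has three steps. On a pair of pants, $R_{g,r}$ is built from unitary hypergeometric systems, and unitarity forces these to be unit-root. Next, $R_{g,r}$ is invariant under the mapping class group, so purity on the moduli space carries good reduction from one degenerating curve to all curves. Finally, Hodge theory gives a rigidity property, from which the periodicity under Frobenius follows.

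Restricting quantum representations to surface groups is an idea of Koberda-Santharoubane \cite{ks}, who discovered that the image is infinite; see also Funar-Lochak \cite{fl}. Detecting the good reduction of a Hurwitz space at its cusps appears in Bouw-Wewers \cite{bw}. The passage from rigidity to arithmeticity follows Simpson \cite{simpson}.

Our second result concerns a given mod $p$ representation $\ol\rho:\pi_1^t(X)\to GL_n(\F)$, where $X$ is a hyperbolic curve of genus $g$ with $b\geq1$ geometric boundary points over a finite field, and $n\geq2$. The eigencharacters of the tame inertia groups form an element $\alpha\in(\Z_{(p)}/\Z)^{bn}$ with sum zero, called the type of $\ol\rho$. We say that $\alpha$ is \emph{$N$-generic} if
\begin{equation}\label{generic}
{\rm dist}(p^j\langle c,\alpha\rangle,\Z)>N/p
\end{equation}
for all $j\geq0$ and all $c\in\Z^{bn}$ whose entries lie in $[-N,N]$ and are not all equal. For fixed $N,b,n$, this excludes a proportion $O(e/p)$ of the types killed by $p^e-1$.

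\begin{theorem}\label{lift}
There is an integer $N=N(g,b,n)$ with the following property. If the type of $\ol\rho$ is $N$-generic, then $\ol\rho$ is absolutely irreducible, and its universal deformation ring with fixed determinant is a finite flat complete intersection over $W(\F)$. In particular, $\ol\rho$ lifts to a representation of $\pi_1^t(X)$ in characteristic zero, and it comes from a cuspidal automorphic representation which is unramified on $X$.
\end{theorem}

This is an analogue of Serre's conjecture without auxiliary level. For coefficients of characteristic $\ell\ne p$, such statements are due to de Jong \cite{dejong} and Gaitsgory \cite{gaitsgory}, and we use de Jong's commutative algebra. For $\ell=p$, Laszlo \cite{laszlo} and Yang \cite{yang} related the problem to families of bundles fixed by Frobenius, and found such families for $p=2$. We exclude them by showing that Frobenius pull-back expands the heights of families of stable parabolic bundles. Excluding periodic curves by height inequalities is a familiar method in dynamics \cite{xie}. Example \ref{example} shows that finiteness fails without genericity, however large $p$ is.

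We do not prove Theorem \ref{main} for $p=2,3,5$; see Question \ref{question}.

The paper is arranged as follows. In the first section, we give a criterion for a representation of a surface group to descend to all curves over finite fields. In the second section, we check it for quantum representations and prove Theorems \ref{main} and \ref{quantum}. In the third section, we prove the height inequality, and in the fourth section we deduce Theorem \ref{lift}. The last two sections are independent of the first two.

\section*{Convention}

We fix an isomorphism $\Qb\cong\C$ and use it to identify these fields, both as base fields and as coefficient fields. The residue field of $\Qb$ is denoted by $k$, and $\F$ denotes a finite subfield of $k$. A complex representation of a finitely generated group is called \emph{bounded} if it is conjugate to one with values in the ring of integers of a finite extension of $\Q_p$. It then extends uniquely to a continuous representation of the profinite completion.

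Curves are smooth and geometrically connected unless we say otherwise. A curve of genus $g$ with $b$ geometric boundary points is hyperbolic if $2g-2+b>0$. A semisimple $p$-adic Lie group means a compact $p$-adic Lie group whose Lie algebra is semisimple and non-zero.

\section{Good reduction of surface group representations}

In this section, we assume $p\geq5$. We reduce the descent of certain representations of a surface group to a condition on pairs of pants.

\subsection{The projective line minus three points}

Put $U:=\mathbb P^1_{\Z}\setminus\{0,1,\infty\}$. Let $\Pi_U$ be the fundamental group of $U(\C)$, with the usual generators $\gamma_0,\gamma_1,\gamma_\infty$. Its completion $\wh\Pi_U=\pi_1(U_{\Qb})$ has an outer action of $\Gal(\Qb/\Q_p)$ and a specialization map onto $\pi_1^t(U_k)$.

\begin{definition}
A semisimple representation of $\Pi_U$ is called good if it is bounded, factors through $\pi_1^t(U_k)$, and has finite orbit under $\Gal(\Qb/\Q_p)$ up to isomorphism.
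\end{definition}

Good representations are closed under sums, summands, duals and tensor products. Characters of finite order prime to $p$ are good. Any orientation preserving homeomorphism of $U(\C)$ is isotopic to an automorphism of $U$, so the definition makes sense for any oriented pair of pants.

\begin{proposition}\label{tripod}
Assume $p\equiv\pm1\bmod r$. Let $\tau$ be a unitary representation of $\Pi_U$ of rank $\leq2$ such that the eigenvalues of the $\tau(\gamma_i)$ are $r$-th roots of unity. Then $\tau$ is good.
\end{proposition}

\begin{proof}
We may assume that $\tau$ is irreducible of rank two. Then, by Riemann's classical results, $\tau$ is determined by the eigenvalues of the three $\tau(\gamma_i)$, and no product of one eigenvalue of each is $1$. The Galois group sends $\gamma_i$ to conjugates of its powers, so the orbit of $\tau$ is finite.

After twisting by a character, we can write the eigenvalues as
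\[(1,\zeta^{a+c}),\qquad(1,\zeta^{b+c}),\qquad(\zeta^{-c},\zeta^{-a-b-c}),\]
where $\zeta$ is a primitive $r$-th root of unity and none of $a,b,c,a+b+c$ is divisible by $r$. Replacing $r$ by a divisor, we may assume $\gcd(a,b,c,r)=1$. Put $O:=\Z_p[\zeta]$, and let $C\to U_O$ be the family of smooth projective curves
\[y^r=z^a(z-1)^b(z-t)^c.\]
For a suitable faithful character $\chi$ of the covering group, $H^1(C_t,\C)_\chi$ has rank two and the above local eigenvalues, so its monodromy is $\tau$. The intersection form on it is an invariant Hermitian form of signature $(h^{1,0}_\chi,h^{0,1}_\chi)$ (see \cite[\S2]{dmostow}). As $\tau$ is irreducible and unitary, this form is definite. Hence, on each of the $\chi$- and $\chi^{-1}$-eigenspaces of $H^1_{\rm dR}(C/U_O)$, the Hodge subbundle is either zero or everything.

Since $p\equiv\pm1\bmod r$, the sum of the idempotents of $\chi$ and $\chi^{-1}$ has coefficients in $\Z_p$. Let $H$ be the corresponding factor of the $p$-divisible group of the Jacobian of $C$. Then $\tau$ is a summand of the dual of $T_pH\otimes\Qb$, and so it is bounded. By Grothendieck-Messing theory \cite{messing}, equivariant lifts of $H$ along a square-zero thickening correspond to equivariant lifts of the Hodge subbundle, and there is only one such lift. So the restriction of $H$ to $O[[t-2]]$ is the pull-back of its fibre at $t=2$.

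Fix $m$. After replacing $O$ by a finite extension, the etale covering $H[p^m]$ of $U_{O[1/p]}$ splits over $O[[t-2]][1/p]$. So the normalization of $U_O$ in it is etale above one closed point, hence above the generic point of the special fibre. By Zariski-Nagata purity it is etale over $U_O$, and by Abhyankar's lemma it is tame along the boundary. Therefore $\tau$ factors through $\pi_1^t(U_k)$.
\end{proof}

\subsection{Degeneration and purity}

Let $\Sigma$ be a closed oriented surface of genus $g\geq2$ with a base point $*$. Let $\Pi$ be its fundamental group and $\Gamma$ the mapping class group of $(\Sigma,*)$. By pushing the base point, we regard $\Pi$ as a normal subgroup of $\Gamma$. Both $\wh\Pi$ and $\wh\Gamma=\pi_1(\cM_{g,1,\Qb})$ are normal in $\pi_1(\cM_{g,1,\Q_p})$.

Let $Y$ be a proper curve of genus $g$ over an algebraically closed field containing $\Qb$. A \emph{marking} of $Y$ is an isomorphism $\pi_1(Y)\cong\wh\Pi$ given by an etale path in $\cM_{g,1,\Qb}$. Two markings differ by an element of $\wh\Gamma$.

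Fix a decomposition of $\Sigma$ into pairs of pants $P$. Each gives a subgroup $\Pi_P\subset\Pi$, defined up to conjugacy. Glue copies of $\mathbb P^1$ at $0,1,\infty$ according to the decomposition, and let $\cY$ be the standard smoothing of this stable curve over $\Z_p[[t]]$, with equation $uv=t$ at the nodes. Let $\Omega$ be the algebraic closure of $\Q_p((t))$. The group $\Gal(\Qb/\Q_p)$ acts on $\Omega$ through the coefficients of Puiseux series. We recall the following known result.

\begin{proposition}\label{degenerate}
There is a marking of $\cY_\Omega$ with the following properties.
\begin{enumerate}
\item The outer action of $\Gal(\Qb/\Q_p)$ on $\wh\Pi$ preserves the conjugacy class of each $\wh\Pi_P$, and induces on it the usual outer action on $\wh\Pi_U$.
\item Suppose that a homomorphism from $\wh\Pi$ to a finite group factors through $\pi_1^t(U_k)$ on each $\wh\Pi_P$. Then it factors through the specialization map to the fundamental group of the geometric fibre of $\cY$ over $k((t))$.
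\end{enumerate}
\end{proposition}

The marking and (1) are constructed by Ihara-Nakamura \cite{in}. Assertion (2) is the theory of tame admissible coverings: the homomorphism defines such a covering of the closed fibre by the van Kampen theorem \cite{saidi}, and this covering deforms to $\cY$ after a tame base change, compatibly with specialization \cite{wewers}.

\begin{proposition}\label{purity}
Let $\Pi'\subset\Pi$ be a subgroup of finite index which is normal in $\Gamma$. Assume that each $\Pi_P\to\Pi/\Pi'$ factors through $\pi_1^t(U_k)$. Then, for every smooth proper curve $\cX$ of genus $g$ over $\ol\Z_p$ and every marking of its generic fibre, $\wh\Pi\to\Pi/\Pi'$ factors through $\pi_1(\cX_k)$.
\end{proposition}

\begin{proof}
Let $S$ be the moduli scheme of one-pointed curves of genus $g$ with symplectic level $3$ structure, and let $\cC\to S$ be the universal curve. The scheme $S$ is smooth over $\Z_p[\mu_3]$ with geometrically connected fibres \cite{dm}. The marked point gives a splitting $\pi_1(\cC_{\Qb})=\wh\Pi\rtimes\pi_1(S_{\Qb})$. Since $\Pi'$ is normal in $\Gamma$, we have the open subgroup $\wh{\Pi'}\rtimes\pi_1(S_{\Qb})$. It defines a covering $\cD\to\cC_{\Qb}$, together with a lift of the marked section. Both are defined over a finite extension $K$ of $\Q_p^{\rm nr}$. Let $O$ be the ring of integers of $K$. It is enough to show that the normalization of $\cC_O$ in $\cD$ is etale over $\cC_O$.

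The fibre of $\cY$ over $k((t))$ gives a geometric point $s$ of $S_k$. Let $S'$ be the strict localization of $S_O$ at $s$. The curve $\cY_\Omega$ gives a geometric point $\eta$ of the connected scheme $S'_K$. By Proposition \ref{degenerate}(2) and the equality $\pi_1(\cC_{S'})=\pi_1(\cC_s)$, the covering $\cD_\eta$ extends to an etale covering $\cD'$ of $\cC_{S'}$. As $S'$ is strictly local, the marked point of $\cD_\eta$ extends to a section.

Over $S'_K$, both $\cD$ and $\cD'$ correspond to the subgroup $\wh{\Pi'}\rtimes\pi_1(S'_K)$, so they are isomorphic. Thus the normalization is etale above $\cC_s$, and hence above the generic point of the irreducible scheme $\cC_k$. Since $\cC_O$ is regular, purity shows that it is etale everywhere.
\end{proof}

\subsection{Periodicity under Frobenius}

\begin{theorem}\label{criterion}
Let $R$ be a bounded unitary representation of $\Gamma$ in which all Dehn twists have finite order. Assume that $R|_{\Pi_P}$ is good for each $P$ in our decomposition. Then, for every proper curve $X$ of genus $g$ over a finite field $\F_q\subset k$, the restriction $R|_{\wh\Pi}$ factors through $\pi_1(X_k)$, and its isomorphism class is fixed by a power of Frobenius.
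\end{theorem}

Before the proof, we show a rigidity lemma. Let $\Gamma'\supset\Pi$ be the intersection of the kernels of all homomorphisms from $\Gamma/\Pi$ to the symmetric group on $\dim R$ letters. It has finite index in $\Gamma$, and its closure is normal in $\pi_1(\cM_{g,1,\Q_p})$.

Let $W$ be an irreducible constituent of the restriction to $\Pi$ of any representation of $\Gamma$ of dimension $\dim R$. Then $\Gamma'$ fixes the isomorphism class of $W$. So it acts on the algebra $\End W$, extending the adjoint action of $\Pi$. We put
\[\ft(W):=\{u\in H^1(\Pi,\End W)^{\Gamma'}\mid u|_{\Pi_P}=0\text{ for all }P\}.\]

\begin{lemma}\label{rigid}
If $W$ is a constituent of $R|_\Pi$, then $\ft(W)=0$.
\end{lemma}

\begin{proof}
Take $\Pi\subset\Gamma''\subset\Gamma'$ of finite index with $\Gamma''/\Pi$ torsion-free, and put $I:=H^1(\Sigma,\End W)^{\Gamma''}$. The algebra $\End W$ is a simple factor of the span of $R(\Pi)$, on which $\Gamma''$ acts by conjugation through $R$. So $\End W$ is a unitary local system on the universal curve over the covering of $\cM_g(\C)$ defined by $\Gamma''$. Its first direct image is a polarized complex variation of Hodge structure. By the theorem of the fixed part (\cite[7.22]{schmid}, \cite[\S1]{deligne}), we have $I=I^{1,0}\oplus I^{0,1}$. The Hermitian form
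\[\langle u,v\rangle=\sqrt{-1}\int_\Sigma\tr(u\wedge v^*)\]
is definite on each of these orthogonal summands. So it is non-degenerate on $I$.

Let $v\in I$ and let $\gamma$ be a curve of the decomposition. We show that $v|_\gamma=0$. Let $T$ be the Dehn twist along $\gamma$. As an element of $\Gamma$, a simple loop is a quotient of two commuting Dehn twists, so its image under $R$ has finite order. Hence we can take $m>0$ such that $T^m\in\Gamma''$, $R(T)^m=1$ and $W(\gamma)^m=1$.

On an annulus $[0,1]\times\R/\Z$ around $\gamma$, with coordinates $(x,y)$, we can represent $v$ by $v_\gamma\,dy$, where $v_\gamma$ is a flat section of $\End W$. The map $T^m$ is $(x,y)\mapsto(x,y+mf(x))$, where $f$ increases from $0$ to $1$. So $(T^m)^*v-v$ is represented by the form $m\,v_\gamma\,df$, which is supported in the annulus. Therefore
\[0=\langle(T^m)^*v-v,v\rangle=\pm\sqrt{-1}\,m\tr(v_\gamma v_\gamma^*),\]
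and $v_\gamma=0$.

Now let $u\in\ft(W)$. It is represented by a form supported in the annuli, where every $v\in I$ is exact. So $\langle u,v\rangle=0$ for all $v\in I$, which gives $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Lift $X$ to $\cX$ over $W(\F_q)$ and choose a marking. The first assertion follows from Proposition \ref{purity}, applied to the kernels on $\Pi$ of the reductions of $R$ modulo powers of $p$.

Take $\sigma\in\Gal(\Qb/W(\F_q)[1/p])$ lifting Frobenius. The curve $\cY$ gives a lift of $\sigma$ to $\pi_1(\cM_{g,1,\Q_p})$. We denote by $R_j$ the conjugate of $R$ by the $j$-th power of this lift. The outer actions of $\sigma$ on $\wh\Pi$ given by $\cX$ and by $\cY$ differ by an element of $\wh\Gamma$. Each $R_j$ is a representation of $\wh\Gamma$, so the $j$-th Frobenius conjugate of $R|_{\wh\Pi}$ is $R_j|_{\wh\Pi}$. It is therefore enough to show, for each constituent $W$ of $R|_\Pi$, that its conjugate $W_j$ is isomorphic to $W$ for some $j>0$.

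By goodness and Proposition \ref{degenerate}(1), there is $m>0$ such that $W_{jm}|_{\Pi_P}\cong W|_{\Pi_P}$ for all $j$ and $P$. Consider the moduli scheme of irreducible representations of $\Pi$ of rank $\dim W$. Let $\mathcal Z$ be the locally closed subscheme of those which are fixed by $\Gamma'$ and whose restriction to each $\Pi_P$ lies in the conjugation orbit of $W|_{\Pi_P}$. It is of finite type and contains all the $W_{jm}$. Its tangent space at $W_{jm}$ is contained in $\ft(W_{jm})$.

The group $H^1(\Pi,\End W)$ equals the continuous cohomology of $\wh\Pi$, and the action of $\Gamma'$ on it extends continuously to its closure. Our lift of $\sigma$ normalizes this closure and preserves the conjugacy class of each $\wh\Pi_P$. Hence it induces isomorphisms $\ft(W_{jm})\cong\ft(W)$, and these spaces vanish by Lemma \ref{rigid}. So all the $W_{jm}$ are isolated points of $\mathcal Z$. Two of them must coincide, and the theorem follows.
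\end{proof}

\section{Quantum representations}

In this section, we check the hypotheses of Theorem \ref{criterion} for quantum representations and prove Theorem \ref{main}.

\subsection{Review}

Let $r\geq5$ and put $A:=e^{\pi\sqrt{-1}/2r}$. A \emph{colour} is an integer in $[0,r-2]$. A triple of colours is \emph{admissible} if it satisfies the triangle inequalities and its sum is even and at most $2r-4$. Put $\theta_c:=(-1)^cA^{c(c+2)}$. The theory $V_{2r}$ of \cite{bhmv} attaches a finite dimensional vector space $V$ to an oriented surface with coloured banded points, or equivalently with coloured boundary components. We use the following properties (see \cite[1.4, 1.14, 4.11]{bhmv}, and \cite{ks} for a summary).

\begin{enumerate}
\item[(a)] The mapping class group acts projectively on $V$. The action preserves a lattice over a cyclotomic ring in which only $2r$ is inverted. For our choice of $A$, it preserves a definite Hermitian form.
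\item[(b)] Cutting along a curve decomposes $V$ as a direct sum, over the colours $c$ of this curve, of the spaces of the cut surface. This is compatible with mapping classes supported away from the curve. The Dehn twist along the curve acts by $\theta_c$ on the summand $c$. The space of a pair of pants has dimension $1$ if its colours are admissible, and $0$ otherwise.
\item[(c)] In genus zero, $V$ is a space of morphisms in the semisimple Temperley-Lieb category, and the action is linear. The half twist of two points of the same colour acts, up to a common scalar, by $(-1)^{c/2}A^{c(c+2)/2}$ on the summand where the curve enclosing them has colour $c$.
\end{enumerate}

From now on, let either $r$ be odd and $x:=r-3$, or $r=8$ and $x:=2$. In both cases $x$ is even. Give the colour $x$ to the base point of $\Sigma$. The twist around this point acts by a scalar, so $\Gamma$ acts projectively on $V(\Sigma;x)$.

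\begin{definition}
We denote by $R_{g,r}$ the representation of $\Gamma$ on $\End V(\Sigma;x)$, and also its restriction to $\Pi$.
\end{definition}

By (a) and (b), it is unitary, it is bounded when $p\nmid2r$, and Dehn twists have finite order in it.

\subsection{Restriction to pairs of pants}

Let $P$ be a pair of pants containing $*$, and give colours $a,b,c$ to its boundary. Let $B(a,b,c)$ be the space attached to $(P,*)$. Pushing $*$ around the boundary component $\partial$ of colour $a$ is the mapping class $T_\delta T_\partial^{-1}$, where $\delta$ encloses $\partial$ and $*$. Its eigenvalues are among the $\theta_{a'}/\theta_a$ with $(a,x,a')$ admissible, and each $a'$ contributes at most one dimension. These numbers are $r$-th roots of unity, because $a'\equiv a\bmod 2$.

By the lantern relation, the product of the three such operators is the scalar $\theta_x$, which is also an $r$-th root of unity. Dividing one of them by $\theta_x$, we make $B(a,b,c)$ a unitary representation of $\Pi_P$ whose local eigenvalues are $r$-th roots of unity. By (b),
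\begin{equation}\label{blocks}
R_{g,r}|_{\Pi_P}\ \text{is a direct sum of representations}\ \Hom(B(a,b,c),B(a',b',c')).
\end{equation}

\begin{lemma}\label{xxx}
There is a unitary representation $\tau$ of $\Pi_P$ of rank two, whose local eigenvalues are $r$-th roots of unity and whose image is dense in $PU(2)$, with the following property. If $r$ is odd, then $B(x,x,x)\cong\tau$. If $r=8$, then $B(x,x,x)$ is the twist of ${\rm Sym}^2\tau$ by a character of order dividing $8$.
\end{lemma}

\begin{proof}
All four colours are equal, so the braid group $\langle\sigma_1,\sigma_2\rangle$ on three strands acts on $B(x,x,x)$. Its central element $(\sigma_1\sigma_2)^3$ acts by a scalar $z$. Projectively, $\Pi_P$ acts as the subgroup $\langle\sigma_1^2,\sigma_2^2\rangle$.

We recall some facts on this braid group \cite{tw}. On a character with $\sigma_i\mapsto\lambda$, the central element acts by $\lambda^6$. On an irreducible representation of rank two in which $\sigma_1$ has eigenvalues $\lambda,\lambda'$, it acts by $-(\lambda\lambda')^3$. An irreducible representation of rank $\leq3$ is determined by the eigenvalues of $\sigma_1$.

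Let $r$ be odd. The possible middle colours are $0,2$, so the rank is two. By (c), the ratio of the eigenvalues of $\sigma_1$ is $-A^4$, which has order $2r\geq10$. Its sixth power is not $1$, so the representation is irreducible. We call it $\tau$.

Let $r=8$ and put $\zeta:=A^4$. The middle colours are $0,2,4$. After scaling, the eigenvalues of $\sigma_1$ are $1,\zeta^5,\zeta^{-5}$. Any representation of rank three with these eigenvalues and with scalar $z$ is irreducible. Indeed, determinants give $z^3=1$. So a constituent of rank one must have $\lambda=1$ and $z=1$. The remaining constituent would then be irreducible of rank two, which gives $z=-1$, a contradiction. Let $\tau$ be the reduced Burau representation in which $\sigma_1$ has eigenvalues $1,\zeta^5$. It is irreducible, and the preceding argument applies also to a twist of ${\rm Sym}^2\tau$. So our representation is a twist of ${\rm Sym}^2\tau$, and it follows that $\tau$ is unitary. The local eigenvalues of $\tau|_{\Pi_P}$ are eighth roots of unity, and hence so are the values of the twisting character on $\Pi_P$.

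In both cases, the images of $\sigma_1,\sigma_2$ in $PU(2)=SO(3)$ under $\tau$ have order $\geq8$ and do not commute. No proper closed subgroup of $SO(3)$ contains two such elements. So the braid group has dense image, and so does the pure braid group, which has finite index.
\end{proof}

\begin{lemma}\label{goodblocks}
If $p\equiv\pm1\bmod r$, every $B(a,b,c)$ is good.
\end{lemma}

\begin{proof}
If $r$ is odd and $(a,x,a')$ is admissible, then $a'=r-2-a\pm1$. So the rank is at most two, and Proposition \ref{tripod} applies.

Let $r=8$. The rank is at most three, and by Proposition \ref{tripod} we need only consider irreducible representations of rank three. The admissibility conditions show that rank three occurs only for $(3,3,2)$, $(3,3,4)$, $(2,2,2)$ and $(2,4,4)$, up to order.

In the first two cases, the equality $\theta_1=\theta_5$ shows that each of the two generators around the components of colour $3$ has an eigenspace of dimension two. So they have a common eigenvector, and the representation is reducible. The case $(2,2,2)$ follows from Lemma \ref{xxx} and Proposition \ref{tripod}.

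Finally, in the Temperley-Lieb category we have $4\cong2\otimes6$ and $6\otimes6\cong0$. The double braiding of the colours $2$ and $6$ is $\theta_4/\theta_2\theta_6=A^{-32}=1$. So, when we replace each strand of colour $4$ by two parallel strands of colours $2$ and $6$, the strands of colour $6$ can be unlinked from the strand of $*$. This gives $B(2,4,4)\cong B(2,2,2)$.
\end{proof}

\subsection{Proof of the existence theorem}

\begin{proof}[Proof of Theorem \ref{quantum}]
The congruence implies $p\geq7$ and $p\nmid2r$. By \eqref{blocks} and Lemma \ref{goodblocks}, Theorem \ref{criterion} applies to $R_{g,r}$.

It remains to examine the image. Take $P$ to be a one-holed torus in $\Sigma$ cut along a curve. The multiplicity of $B(x,x,x)$ in $V(\Sigma;x)$ is the dimension of the space attached to a surface of genus $g-1$ with one boundary component of colour $x$. This is non-zero, because $(x/2,x/2,x)$ is admissible and the other handles can be given the colour $0$. So $R_{g,r}|_{\Pi_P}$ contains $\End B(x,x,x)$, whose image is not virtually abelian by Lemma \ref{xxx}.
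\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $p=7$, put $r:=8$. If $p\geq11$, let $r$ be the odd one of the two integers $(p\pm1)/2$. Then Theorem \ref{quantum} applies.

First let $X$ be proper of genus $g\geq3$. Let $G$ be the image of $\pi_1(X_k)$ in the direct sum of the finitely many Frobenius conjugates of $R_{g,r}$. It is a compact $p$-adic Lie group. Its Lie algebra is reductive, because the representation is semisimple, and it is not abelian. So its derived algebra $\fs$ is semisimple and non-zero. The kernel of $\pi_1(X_k)\to G$ is normal in $\pi_1(X)$. Hence conjugation gives a continuous homomorphism
\[\pi_1(X)\lra\Aut(\fs).\]
Its image contains the adjoint image of $G$, which is open. So this image is a quotient of $\pi_1(X)$ with Lie algebra $\fs$.

The algebra $\fs$ surjects onto the derived Lie algebra $\fs_0$ of the $p$-adic closure of $R_{g,r}(\Pi)$. The group $\Gamma$ acts non-trivially on $\fs_0$, since $\Pi$ does. For $g\geq3$, any complex representation of $\Gamma$ of dimension $<2g$ is trivial, by Franks-Handel \cite{fh}. Thus $\dim\fs\geq2g$.

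Now let $X$ be any hyperbolic curve. It has connected tame etale coverings $Y$, possibly with larger constant fields, such that $\ol Y$ has arbitrarily large genus. The group $\pi_1^t(Y)$ is open in $\pi_1^t(X)$ and surjects onto $\pi_1(\ol Y)$. Induce to $\pi_1^t(X)$ the representation on $\fs$ obtained for $\ol Y$. The Lie algebra of the image lies in a product of copies of $\fs$ and surjects onto each factor. So it is semisimple of dimension $\geq\dim\fs$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
A semisimple $p$-adic Lie group has an irreducible representation on which its Lie algebra acts faithfully, namely a suitable constituent of a tensor power of the adjoint representation. This holds over $\Q_p$ and over $\Qb$, and the determinant has finite order. The first assertion now follows from Theorem \ref{main}. For the second, apply Crew's equivalence \cite{crew} and Abe's theorem \cite{abe}. The latter attaches to an irreducible overconvergent $F$-isocrystal on $X$ with finite determinant a cuspidal representation, unramified on $X$, whose Satake parameters are the Frobenius eigenvalues.
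\end{proof}

For $p\leq5$, the congruence $p\equiv\pm1\bmod r$ forces $r\in\{1,2,3,4,6\}$, and our construction gives nothing.

\begin{question}\label{question}
Is Theorem \ref{main} true for $p=2,3,5$?
\end{question}

\section{Heights of parabolic bundles}

In this section, we fix $g\geq0$, $b\geq1$ and $n\geq2$ with $2g-2+b>0$, and we show that Frobenius pull-back expands heights. Let $(\ol X,Z)$ be a proper curve of genus $g$ with $b$ marked points over an algebraically closed field $\kappa$ of characteristic $\ne2$. The letter $S$ denotes a proper curve over $\kappa$.

\subsection{Heights}

A \emph{flagged bundle} is a vector bundle $E$ of rank $n$ on $\ol X$ with a chain
\[E=E_x^0\supset E_x^1\supset\dots\supset E_x^n=E(-x)\]
for each $x\in Z$, whose quotients $L_{x,i}:=E_x^{i-1}/E_x^i$ have length one. Weights $0<\alpha_{x,1}<\dots<\alpha_{x,n}<1$ make it a parabolic bundle. We always require $\pdeg E=\deg E+\sum\alpha_{x,i}=0$.

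From this set of weights, remove the hyperplanes on which a non-empty proper partial sum of the $\alpha_{x,i}$ is an integer. The connected components of the rest are called \emph{chambers}, and there are finitely many of them. In a chamber $\fc$, semistability is equivalent to stability and does not depend on the weights. We choose a rational point $\beta$ in each chamber.

For a family $E$ of flagged bundles with projection $\pi$ to the base, consider the $\Q$-line bundle
\[\Theta_\alpha(E):=(\det R\pi_*E)^{-1}\otimes(\det E_{x_0})^{1-g}\otimes\bigotimes L_{x,i}^{-\alpha_{x,i}},\]
where $x_0$ is the first marked point. Let $B$ be an affine scheme of finite type over $\Z[1/2]$, carrying a family of pointed curves in which every $(\ol X,Z)$ occurs. We use the following standard facts. The flagged bundles stable for $\fc$ have a projective moduli scheme $M\to B$. It is fine, since scalars act on $L_{x_0,1}$ with weight one. For rational $\alpha\in\fc$, the bundle $\Theta_\alpha$ descends to an ample $\Q$-line bundle on $M$. (See \cite{ms}, \cite{my}; the polarization is written out in \cite[\S3]{sz}, and the quotient construction works over $B$ by \cite{seshadri}.)

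For a family $E$ on $\ol X\times S$, the Riemann-Roch theorem shows that the degree of $\Theta_\alpha(E)$ is
\[H_\alpha(E):=-\ch_2(E)-\sum\alpha_{x,i}\deg L_{x,i}.\]
This is an affine function of $\alpha$ with integer coefficients. If the generic fibre of $E$ is stable, it defines a morphism $f:S\to M$, and we put $h(E):=\deg f^*\Theta_\beta$. This number depends only on the generic fibre, and it is positive unless $f$ is constant.

\begin{lemma}\label{minimal}
Let $E,E'$ be families on $\ol X\times S$ which agree away from the fibre over $s\in S$. If $E_s$ is stable for $\fc$ and $E'_s$ is not, then $H_\alpha(E')>H_\alpha(E)$ for all $\alpha\in\fc$.
\end{lemma}

\begin{proof}
Let $t$ be a parameter at $s$. Twisting by a fibre does not change $H_\alpha$. So we may assume that, at the generic point of the fibre, $E$ has a basis $e_i$ and $E'$ has the basis $t^{a_i}e_i$, with $0=a_1\leq\dots\leq a_n$ and $a_n>0$.

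Put $E_0:=E$ and define $E_j$ inductively, with basis $t^{\min(a_i,j)}e_i$ at this point. Namely, let $Q_j$ be the quotient of $(E_j)_s$ by the subbundle generically spanned by the basis vectors with $a_i\leq j$, with its induced chains. Let $E_{j+1}$ be the kernel of $E_j\to Q_j$, formed for every member of the chains. Then $E_{a_n}=E'$ and
\[H_\alpha(E_{j+1})-H_\alpha(E_j)=\pdeg Q_j.\]
For $0\leq j<a_n$, let $F_j\subset E_s$ be the non-zero proper subbundle generically spanned by the $e_i$ with $a_i\leq j$. Multiplication by $t^j$ induces a parabolic morphism $E_s/F_j\to Q_j$ which is generically an isomorphism. So $\pdeg Q_j\geq\pdeg(E_s/F_j)>0$.
\end{proof}

A stable generic fibre extends to a family of stable bundles. So the lemma shows that $H_\alpha(E)\geq0$ on $\fc$ whenever the generic fibre of $E$ is stable.

\subsection{Families with connections}

A \emph{connection} on a family of flagged bundles means a logarithmic connection in the direction of $\ol X$ which preserves the chains. Its residues act on the $L_{x,i}$ by functions $\nu_{x,i}$, called the exponents. The next lemma is a version in families of the Atiyah-Weil obstruction.

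\begin{lemma}\label{atiyah}
Let $E$ be a family on $\ol X\times S$ which is constant over a dense open subset of $S$. Assume that, locally on $S$, it has a connection with given exponents $\nu\in\kappa^{bn}$. Then $H_\nu(E)=0$ in $\kappa$.
\end{lemma}

\begin{proof}
Let $\cP\subset\mathcal End\,E$ be the sheaf of endomorphisms preserving the chains. Let $\cN\subset\cP\otimes\Omega_{\ol X}(Z)$ consist of the sections whose residues act by zero on all $L_{x,i}$. The trace gives a pairing $\cN\otimes\cP\to\Omega_{\ol X}$. Local connections with exponents $\nu$ form a torsor, with class $u_\nu\in H^1(\cN)$. Local connections in the direction of $S$ which preserve the chains form a torsor, with class $v\in H^1(\cP\otimes\Omega_S)$. Up to a universal sign, we have
\[\tr(u_\nu\cup v)=H_\nu(E)\quad\text{in }H^2(\Omega_{\ol X}\otimes\Omega_S)=\kappa.\]
Indeed, for $\nu=0$ this is the formula for $\ch_2$ in terms of the two components of the Atiyah class. The difference $u_\nu-u_0$ is, up to sign, the boundary of $\nu$ in the residue sequence, so it contributes $\sum\nu_{x,i}\deg L_{x,i}$. The relative sign is fixed by the fact that $\cO(x)$ has a connection with exponent $-1$.

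By assumption, the image of $u_\nu$ in $H^0(S,R^1\pi_*\cN)$ is zero. So $u_\nu$ comes from $H^1(S,\pi_*\cN)$. On this group, the product with $v$ is induced by a homomorphism of sheaves
\[\pi_*\cN\lra R^1\pi_*\Omega_{\ol X}\otimes\Omega_S=\Omega_S.\]
This homomorphism vanishes where $E$ is constant, and hence everywhere.
\end{proof}

Put $\mu_0:=(n-1)(2g-2+b)$.

\begin{proposition}\label{uniform}
There is an integer $N_0=N_0(g,b,n)$ with the following property. Let $E$ be a family on $\ol X\times S$ with a connection with exponents $\nu\in\kappa^{bn}$. Assume that
\begin{enumerate}
\item the generic fibre is stable for $\fc$, and all fibres satisfy $\mu_{\max}\leq\mu_0$ as vector bundles;
\item $\ell(\nu)\neq0$ in $\kappa$ for every affine function $\ell$ which has integer coefficients in $[-N_0,N_0]$ and is positive on $\fc$.
\end{enumerate}
Then $H_\beta(E)\leq N_0\,h(E)$.
\end{proposition}

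\begin{proof}
We may fix $\fc$. Put $T:=M\times\mathbb A^{bn}$. A family as above gives a morphism $(f,\nu):S\to T$. By Noetherian induction, it suffices to prove the following: every integral closed subscheme $T'\subset T$ has a dense open subset $T''$ such that the proposition holds, with some $N_0$, for the families whose generic point maps to $T''$.

Flagged bundles of the given degree with $\mu_{\max}\leq\mu_0$, endowed with a connection, form a stack of finite type over $B$. Let $D$ be a smooth atlas of finite type, with tautological family $\cE$. Let $D^s\subset D$ be the stable locus, and let $\varphi:D^s\to T$ be the classifying map. Let $Y\subset D\times_BT'$ be the reduced closure of the graph of $\varphi$ over $T'$. As $T$ is separated, this graph is the part $Y^s$ of $Y$ lying over $D^s$. Put $\partial Y:=Y\setminus Y^s$. We distinguish two cases.

First assume that $\partial Y$ does not dominate $T'$. Take $m>0$ such that $\Theta_\beta^m$ is a line bundle having a section $w$ on $T$ which vanishes on the image of $\partial Y$ but not on $T'$. Let $T''$ be the locus in $T'$ where $w\neq0$. On $Y^s$ we have a canonical isomorphism $\iota$ from $\Theta_\beta(\cE)^m$ to the pull-back of $\Theta_\beta^m$. Since $Y^s$ contains the locus $w\ne0$, the map $w^a\iota$ extends to $Y$ for some $a\geq0$.

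Let $E$ be a family whose generic point maps to $T''$. For each $s\in S$, its restriction to $\Spec\wh\cO_{S,s}$ lifts to $D$, and so gives a morphism to $Y$. Hence the non-zero rational map
\[w^a\iota:\Theta_\beta(E)^m\dashrightarrow f^*\Theta_\beta^{m(a+1)}\]
is regular on all of $S$. This gives $H_\beta(E)\leq(a+1)h(E)$.

Next assume that $\partial Y$ dominates $T'$. Let $(\xi,\nu_0)$ be a geometric generic point of $T'$, with values in $\kappa_0$. In the fibre of $Y$ over it, $Y^s$ is dense and $\partial Y$ is not empty. So this fibre contains a curve which meets both. It gives a proper curve $S$ over $\kappa_0$, a point $s\in S$, and a family with connection near $s$ whose exponents are $\nu_0$. The fibre at $s$ is not stable, and the family is isomorphic to the constant family $\xi$ on a punctured neighborhood of $s$. In particular, $\xi$ has a connection with exponents $\nu_0$.

Glue this family to the constant family on $S\setminus\{s\}$, call the result $E'$, and put $\ell(\alpha):=H_\alpha(E')$. By Lemma \ref{minimal}, $\ell$ is positive on $\fc$. By Lemma \ref{atiyah}, $\ell(\nu_0)=0$, and so $\ell(\nu)$ vanishes on $T'$. If $N_0$ bounds the coefficients of $\ell$, no family mapping to $T'$ satisfies (2), and there is nothing to prove.
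\end{proof}

\subsection{Frobenius pull-back}

Let $\kappa=k$, and let $F:\ol X\to\ol X^{(p)}$ be the relative Frobenius. Parabolic bundles with weights in $\Z_{(p)}$ are vector bundles on stacks of roots \cite{borne}, so they can be pulled back by $F$.

Explicitly, let $E'$ be a family on $\ol X^{(p)}\times S$ with weights $\alpha'$. Let $e_i$ be a local basis adapted to the chain at $x$, and let $z$ be a parameter at $x$. Then the pull-back $E=F^*E'$ has the local basis $z^{-\lfloor p\alpha'_{x,i}\rfloor}F^*e_i$, with weights
\[\alpha=p\alpha'-\lfloor p\alpha'\rfloor.\]
We suppress the reordering of these weights. The canonical connection, for which the $F^*e_i$ are horizontal, has exponents $\nu=-\lfloor p\alpha'\rfloor$. The bundle $E$ is obtained from the ordinary pull-back by adding $\lfloor p\alpha'_{x,i}\rfloor$ copies of each $L_{x,i}$. Hence
\begin{equation}\label{scale}
H_\alpha(E)=p\,H_{\alpha'}(E').
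\end{equation}

\begin{theorem}\label{expand}
There is an integer $N=N(g,b,n)\geq n$ with the following property. Assume that $\alpha'$ is $N$-generic, that all fibres of $E'$ are stable, and that the generic fibre of $F^*E'$ is stable. Then $h(F^*E')\geq2h(E')$.
\end{theorem}

\begin{proof}
Genericity implies that $p>2N$ and that $\alpha',\alpha$ lie in chambers $\fc',\fc$. Let $\beta',\beta$ be their chosen points. We take $N\geq(bn+1)N_0$, and we check the hypotheses of Proposition \ref{uniform} for $E=F^*E'$.

By Cartier descent, a non-zero horizontal subbundle of $E_s$ is the pull-back of a parabolic subbundle of $E'_s$. So its parabolic degree, and hence its degree, is at most $0$. If a step of the Harder-Narasimhan filtration of the vector bundle $E_s$ is not horizontal, its second fundamental form shows that the slope drops there by at most $2g-2+b$. Looking at the first horizontal step, we obtain $\mu_{\max}(E_s)\leq\mu_0$. This proves (1).

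Let $\ell=c_0+\langle c,\cdot\rangle$ be as in (2), and suppose that $\ell(\nu)=0$ in $k$. Then $c_0-\langle c,\lfloor p\alpha'\rfloor\rangle=pm$ for an integer $m$, and
\[0<\ell(\alpha)=p\,(m+\langle c,\alpha'\rangle)\leq(bn+1)N_0\leq N.\]
By \eqref{generic}, all entries of $c$ are equal. But then $\langle c,\alpha'\rangle$ is an integer, so $\ell(\alpha)\geq p$, a contradiction. Thus (2) holds, and $H_\beta(E)\leq N_0h(E)$.

The chambers are finitely many bounded polytopes. Their facets lie on hyperplanes $\langle c,\cdot\rangle\in\Z$, where the entries of $c$ are $0,\pm1$ and are not all equal. So there is a constant $C$, depending only on $b$ and $n$, such that
\[\psi(\alpha)\leq C\psi(\beta),\qquad\psi'(\alpha')\geq\frac{N}{Cp}\,\psi'(\beta')\]
for all non-negative affine functions $\psi$ on $\fc$ and $\psi'$ on $\fc'$. To see this, prolong the segment from $\alpha$ beyond $\beta$, and the segment from $\beta'$ beyond $\alpha'$; the second prolongation is bounded below by \eqref{generic}. Applying this to $H(E)$ and $H(E')$ and using \eqref{scale}, we obtain
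\[\frac NC\,h(E')\leq pH_{\alpha'}(E')=H_\alpha(E)\leq CH_\beta(E)\leq CN_0\,h(E).\]
So it is enough to take $N\geq2C^2N_0$ as well.
\end{proof}

\section{Lifting of tame representations}

In this section, we prove Theorem \ref{lift}, with $N$ as in Theorem \ref{expand}.

\begin{proposition}\label{finite}
Let $(\ol X,Z)$ be defined over $\F_q$, with all points of $Z$ rational. Let $\alpha$ be $N$-generic weights such that $(q-1)\alpha$ is integral. Then only finitely many stable parabolic bundles on $\ol X_k$ with weights $\alpha$ are isomorphic to their pull-back by ${\rm Fr}_q\times{\rm id}_k$.
\end{proposition}

\begin{proof}
These bundles form a closed subset of the open subset of the moduli space where the pull-back is stable. If this subset is infinite, it contains a curve. So we obtain a family $E$ on some $\ol X_k\times S$, with $h(E)>0$, whose generic fibre is isomorphic to its pull-back.

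Write $q=p^e$ and factor ${\rm Fr}_q\times{\rm id}$ into $e$ relative Frobenius maps. The intermediate pull-backs of the generic fibre are semistable, because the last one is. By genericity they are stable. Applying Theorem \ref{expand} to their stable extensions, we get $h(E)\geq2^eh(E)$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
The parabolic bundle $E$ attached to $\ol\rho$ has weights $\pm\alpha$ modulo $\Z$, and it is trivialized by a finite covering. So it is semistable of degree $0$, and hence stable. A subrepresentation of $\ol\rho|_{\pi_1^t(X_k)}\otimes k$ gives a parabolic subbundle of degree $0$. Hence this restriction is irreducible.

Let $\rho:\pi_1^t(X)\to GL_n(\F'[[t]])$ be a continuous lift of $\ol\rho$, with $\F'/\F$ finite. We show that, after enlarging $\F'$, the restriction of $\rho$ to $\pi_1^t(X_k)$ is isomorphic to the constant lift. For this we may enlarge the base field $\F_q$. So we may assume that $\F'=\F_q$ and that Proposition \ref{finite} applies.

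The kernel of reduction modulo $t$ is a pro-$p$ group. So the tame inertia groups act in $\rho$ through quotients of order dividing $q-1$, and $\rho$ is a local system on the stack of $(q-1)$-th roots of $(\ol X,Z)$. Katz's equivalence \cite[4.1.1]{katz} between local systems and Frobenius modules, together with Grothendieck's existence theorem, gives a family $\cE$ of parabolic bundles over $\F_q[[t]]$ with special fibre $E$, and an isomorphism
\[\Phi:({\rm Fr}_q\times{\rm id})^*\cE\overset{=}{\lra}\cE.\]
By Proposition \ref{finite}, the classifying map of $\cE$ is constant. So $\cE\cong E\otimes\F_q[[t]]$. As $E$ is simple, $\Phi$ is the product of its special fibre and a unit of $\F_q[[t]]$. This unit corresponds to a character of $\Gal(k/\F_q)$, which proves our assertion.

Return to the original base field. By Schur's lemma, $\rho$ is the twist of the constant lift by a character with values in $1+t\F'[[t]]$. If $\det\rho$ is constant, this character is trivial, because $p>n$.

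Let $\mathcal R$ be the universal deformation ring of $\ol\rho$ with determinant the Teichm\"uller lift of $\det\ol\rho$. We have shown that every local $W(\F)$-homomorphism $\mathcal R\to\F'[[t]]$ factors through $\F$. So $\mathcal R/p$ is Artinian.

The maximal pro-$p$ quotient of an open subgroup of $\pi_1^t(X_k)$ is that of a proper curve, which is free. So $\pi_1^t(X_k)$ has $p$-cohomological dimension $\leq1$. By the Hochschild-Serre spectral sequence, $H^2(\pi_1^t(X),{\rm ad}^0\ol\rho)$ is the space of Frobenius coinvariants of the finite group $H^1(\pi_1^t(X_k),{\rm ad}^0\ol\rho)$, and $H^1(\pi_1^t(X),{\rm ad}^0\ol\rho)$ surjects onto the invariants. Thus $h^2\leq h^1$. So $\mathcal R$ is the quotient of a power series ring over $W(\F)$ in $h^1$ variables by at most $h^1$ elements. Since $\mathcal R/p$ is Artinian, these elements and $p$ form a regular sequence. Therefore $\mathcal R$ is a finite flat complete intersection.

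Any $\ol\Z_p$-point of $\mathcal R$ is an irreducible lift with finite determinant and finite local monodromy. By Tsuzuki's theorem \cite{tsuzuki}, it defines an irreducible overconvergent unit-root $F$-isocrystal. By \cite{abe}, this corresponds to a cuspidal automorphic representation unramified on $X$.
\end{proof}

\begin{example}\label{example}
Let $p\geq5$, put $f(x):=x^3-x$, and let $X:=\mathbb P^1_{\F_p}\setminus\{0,\pm1,\infty\}$. Let $\Lambda$ be the complete local ring of the curve $s^2=f(t)$ over $\F_p$ at an affine closed point where $s\neq0$. The matrix
\[\Phi(x):=\begin{pmatrix}s&x-t\\x^2+xt+t^2-1&-s\end{pmatrix}\]
has determinant $-f(x)$. Regarded as a Frobenius module for ${\rm Fr}_p\times{\rm id}$, it defines a representation $\rho:\pi_1(X)\to GL_2(\Lambda)$.

This representation is tame. At a root of $f$, with parameter $z$, the matrix $\Phi$ is nilpotent and $\det\Phi$ has a simple zero. Choose a basis over $\Lambda$ with $\Phi e_1\equiv0$ and $\Phi e_2\equiv e_1$ modulo $z$, and put $z=u^{p^2-1}$. In the basis $u^{-p}e_1,u^{-1}e_2$, the Frobenius matrix is regular and invertible. At infinity the same argument applies to $x^{-2}\Phi$, and the scalar $x^2$ defines a tame character.

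At a point of $X(\F_p)$, Frobenius has trace $0$ and determinant in $\F_p$, so it has finite order. At a point $\{y,y'\}$ of degree two, its trace is
\[\tr\Phi(y)\Phi(y')=(yy'-1)(y+y')-t(y-y')^2,\]
which is transcendental over $\F_p$. So the image of $\rho$ is infinite. This image is topologically generated by the geometric image and one Frobenius element of finite order, so the geometric image is infinite. Thus the constancy of deformations in characteristic $p$, on which Theorem \ref{lift} rests, fails without genericity for $(g,b,n)=(0,4,2)$ and every $p\geq5$.
\end{example}

\begin{thebibliography}{99}
\bibitem{abe} T.~Abe, {\it Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. {\bf 31}(2018), 921--1057.
\bibitem{bhmv} C.~Blanchet, N.~Habegger, G.~Masbaum and P.~Vogel, {\it Topological quantum field theories derived from the Kauffman bracket}, Topology {\bf 34}(1995), 883--927.
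\bibitem{borne} N.~Borne, {\it Fibr\'es paraboliques et champ des racines}, Int. Math. Res. Not. 2007, no. 16.
\bibitem{bw} I.~Bouw and S.~Wewers, {\it Reduction of covers and Hurwitz spaces}, J. Reine Angew. Math. {\bf 574}(2004), 1--49.
\bibitem{crew} R.~Crew, {\it $F$-isocrystals and $p$-adic representations}, Proc. Sympos. Pure Math. {\bf 46}, Part 2 (1987), 111--138.
\bibitem{dejong} A.~J.~de Jong, {\it A conjecture on arithmetic fundamental groups}, Israel J. Math. {\bf 121}(2001), 61--84.
\bibitem{deligne} P.~Deligne, {\it Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Progr. Math. {\bf 67}(1987), 1--19.
\bibitem{dmostow} P.~Deligne and G.~D.~Mostow, {\it Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IHES {\bf 63}(1986), 5--89.
\bibitem{dm} P.~Deligne and D.~Mumford, {\it The irreducibility of the space of curves of given genus}, Publ. Math. IHES {\bf 36}(1969), 75--109.
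\bibitem{fm} J.-M.~Fontaine and B.~Mazur, {\it Geometric Galois representations}, in Elliptic curves, modular forms, and Fermat's last theorem, Int. Press, 1995, 41--78.
\bibitem{fh} J.~Franks and M.~Handel, {\it Triviality of some representations of ${\rm MCG}(S_g)$ in $GL(n,\C)$, ${\rm Diff}(S^2)$ and ${\rm Homeo}(\mathbb T^2)$}, Proc. Amer. Math. Soc. {\bf 141}(2013), 2951--2962.
\bibitem{fl} L.~Funar and P.~Lochak, {\it Profinite completions of Burnside-type quotients of surface groups}, arXiv:1702.07866.
\bibitem{gaitsgory} D.~Gaitsgory, {\it On de Jong's conjecture}, Israel J. Math. {\bf 157}(2007), 155--191.
\bibitem{in} Y.~Ihara and H.~Nakamura, {\it On deformation of maximally degenerate stable marked curves and Oda's problem}, J. Reine Angew. Math. {\bf 487}(1997), 125--151.
\bibitem{katz} N.~M.~Katz, {\it $p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. {\bf 350}(1973), 69--190.
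\bibitem{ks} T.~Koberda and R.~Santharoubane, {\it Quotients of surface groups and homology of finite covers via quantum representations}, Invent. Math. {\bf 206}(2016), 269--292.
\bibitem{koshikawa} T.~Koshikawa, {\it Overconvergent unit-root $F$-isocrystals and isotriviality}, arXiv:1511.02884.
\bibitem{laszlo} Y.~Laszlo, {\it A non-trivial family of bundles fixed by the square of Frobenius}, C. R. Acad. Sci. Paris {\bf 333}(2001), 651--656.
\bibitem{my} M.~Maruyama and K.~Yokogawa, {\it Moduli of parabolic stable sheaves}, Math. Ann. {\bf 293}(1992), 77--99.
\bibitem{ms} V.~B.~Mehta and C.~S.~Seshadri, {\it Moduli of vector bundles on curves with parabolic structures}, Math. Ann. {\bf 248}(1980), 205--239.
\bibitem{messing} W.~Messing, {\it The crystals associated to Barsotti-Tate groups}, Lecture Notes in Math. {\bf 264}, Springer, 1972.
\bibitem{ns} M.~S.~Narasimhan and C.~S.~Seshadri, {\it Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. {\bf 82}(1965), 540--567.
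\bibitem{saidi} M.~Sa\"idi, {\it Rev\^etements mod\'er\'es et groupe fondamental de graphe de groupes}, Compositio Math. {\bf 107}(1997), 319--338.
\bibitem{schmid} W.~Schmid, {\it Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. {\bf 22}(1973), 211--319.
\bibitem{seshadri} C.~S.~Seshadri, {\it Geometric reductivity over arbitrary base}, Adv. Math. {\bf 26}(1977), 225--274.
\bibitem{shiho} A.~Shiho, {\it Parabolic log convergent isocrystals}, arXiv preprint, October 2010.
\bibitem{simpson} C.~T.~Simpson, {\it Higgs bundles and local systems}, Publ. Math. IHES {\bf 75}(1992), 5--95.
\bibitem{sz} X.~Sun and M.~Zhou, {\it $F$-regular type of moduli spaces and Verlinde formula}, arXiv:1802.08392.
\bibitem{tsuzuki} N.~Tsuzuki, {\it Finite local monodromy of overconvergent unit-root $F$-isocrystals on a curve}, Amer. J. Math. {\bf 120}(1998), 1165--1190.
\bibitem{tw} I.~Tuba and H.~Wenzl, {\it Representations of the braid group $B_3$ and of $SL(2,\Z)$}, Pacific J. Math. {\bf 197}(2001), 491--510.
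\bibitem{weng} L.~Weng, {\it Stability and arithmetic}, Adv. Stud. Pure Math. {\bf 58}(2010), 225--359.
\bibitem{wewers} S.~Wewers, {\it Deformation of tame admissible covers of curves}, in Aspects of Galois theory, London Math. Soc. Lecture Note Ser. {\bf 256}(1999), 239--282.
\bibitem{xie} J.~Xie, {\it Algebraic dynamics and recursive inequalities}, arXiv preprint, 2024.
\bibitem{yang} Y.~Yang, {\it The fixed point locus of the Verschiebung on $\cM_X(2,0)$ for genus-$2$ curves $X$ in characteristic $2$}, arXiv:1111.5887.
\end{thebibliography}
\end{document}
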